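\documentclass[a4paper,reqno,12pt]{amsart}
\title[Parametrising integral points]{Integral points on affine complete intersections:\\ A polynomial parametrisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72, 11D85, 11P55, 14G05}
\keywords{Polynomial families, forms in many variables, Hardy--Littlewood method}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\F{\mathbb F}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B#1{\mathbf{#1}}
\def\cal#1{\mathcal{#1}}
\def\bxi{\bm{\xi}}
\def\ii{\mathrm i}
\def\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\codim}{codim}

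\begin{document}

\begin{abstract}
Let $f_1,\ldots,f_R$ be integral polynomials of degree at most $d$ in $n$ variables which define a smooth affine variety and whose leading forms constitute a non-singular system. We show that their common integer zeros are a finite union of polynomial families, provided that $n$ is large enough in terms of $d$ and $R$. In particular, this solves the analogue of Skolem's parametrisation problem for the equation $F(\B x)=m$, where $F$ is any non-singular form in sufficiently many variables. The families can be computed.
\end{abstract}

\maketitle

\section{Introduction}

The classical way to solve a Diophantine equation is to write down formul{\ae} that produce all of its solutions. A subset of $\Z^n$ is called a \emph{polynomial family} if it is the image of some $\Z^N$ under a polynomial map with integer coefficients, and one asks whether the integer solutions of a given equation are a finite union of such families. For $x_1x_2-x_3x_4=0$ this is an exercise. For the inhomogeneous equation $x_1x_2-x_3x_4=1$ the question was raised by Skolem \cite{skolem} in 1938, and it stayed open until Vaserstein \cite{vas} parametrised $\mathrm{SL}_2(\Z)$ some seventy years later. Vaserstein deduced that finitely many families suffice for
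\begin{align*}
	x_1x_2+x_3x_4+Q(x_5,\ldots,x_n)=m,
\end{align*}
where $Q$ is any integral quadratic form. The parametrisation of $\mathrm{SL}_2$ has since been carried over to all rings of integers by Larsen and Nguyen \cite{LN}, and to function fields by Nguyen \cite{nguyen}. These arguments depend on a group structure. The question for general equations is Problem~1 in Grechuk's list \cite{grechuk2}, and in higher degree it has been answered mostly for equations with very few monomials or equations that reduce to quadratic ones (see \cite{grechuk1}).

When the number of variables is large, the solutions can be counted. By work of Birch \cite{birch} and of Browning and Heath-Brown \cite{bhb}, they are then as plentiful as the local conditions permit, but this gives no formula for them. On the geometric side, smooth hypersurfaces of large dimension are unirational over $\C$ by a theorem of Harris, Mazur and Pandharipande \cite{hmp}, and Chen and Zhu \cite{CZ} constructed complex polynomial curves through prescribed points of affine complete intersections of low degree. Even over $\Q$, a rational parametrisation would not answer our question. It need not reach every point, and for an inhomogeneous equation its denominators cannot be cleared.

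In this paper we solve the problem for smooth systems of arbitrary degree in many variables. Let $f_1,\ldots,f_R\in\Z[x_1,\ldots,x_n]$ have degrees $d_1,\ldots,d_R$ between $2$ and $d$, and denote their leading forms by $F_1,\ldots,F_R$. We call a system of $R$ forms \emph{non-singular} if its Jacobian matrix has rank $R$ at every non-trivial complex zero. We say that the variety $\cal V$ defined by $\B f(\B x)=\bm 0$ is \emph{smooth} if the Jacobian matrix of $\B f$ has rank $R$ at every point of $\cal V(\C)$.

\begin{thm}\label{T1.1}
	There is a number $n_0(d,R)$ with the following property. Suppose that $n\ge n_0(d,R)$, that $\B F$ is non-singular and that $\cal V$ is smooth. Then $\cal V(\Z)$ is a finite union of polynomial families. These have degree $O_{d,R}(1)$ and involve $O_{d,R}(n)$ parameters, and there is an algorithm which computes them from $\B f$.
\end{thm}

Note that the degrees may be even, and that nothing is assumed about the real locus. In particular, $\cal V(\R)$ need not contain any line. The following case seems worth recording separately.

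\begin{thm}\label{T1.2}
	Let $F\in\Z[x_1,\ldots,x_n]$ be a non-singular form of degree $d\ge 2$, and suppose that $n\ge n_0(d,1)$. Then for every $m\in\Z$ the integer solutions of $F(\B x)=m$ are a finite union of polynomial families.
\end{thm}

Thus, for large $n$, finitely many polynomial identities account for all integer solutions of $x_1^3+\ldots+x_n^3=m$, and the same is true of $x_1^4-x_2^4-\ldots-x_n^4=1$. We know of no earlier example of a smooth affine hypersurface with non-singular leading form of degree at least three whose integer points are Zariski dense and have been parametrised in this way.

Both results come from a statement that is uniform in the right hand side. For $\B x\in\Z^n$, write $\Delta(\B x)$ for the greatest common divisor of the $R\times R$ minors of the Jacobian matrix of $\B f$ at $\B x$.

\begin{thm}\label{T1.3}
	Suppose that $n\ge n_0(d,R)$ and that $\B F$ is non-singular, and let $q\in\N$. Then there exist a constant $C$ and finitely many polynomial maps $\Phi_j(\B m,\B u)$ with rational coefficients, each satisfying $\B f(\Phi_j(\B m,\B u))=\B m$ identically, for which the following holds. Whenever $\B x\in\Z^n$ satisfies $\Delta(\B x)\mid q$ and
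	\begin{align}\label{1.1}
		|\B x|^{d_l}\ge C(1+|f_l(\B x)|)\qquad(1\le l\le R),
	\end{align}
	one has $\B x=\Phi_j(\B f(\B x),\B u)$ for some $j$ and some integer vector $\B u$.
\end{thm}

Simple examples explain the shape of these statements. One family is not enough in general, since the hyperboloid $x_1^2-x_2^2-\ldots-x_n^2=1$ has integer points on both of its sheets. Definite forms show that \eqref{1.1} cannot be omitted. Some condition on the leading forms is needed, because $x_1^2-2x_2^2=1$ defines a smooth variety in any number of variables, and every polynomial solution has constant $x_1$ and $x_2$. Finally, Theorem~\ref{T1.1} is false over $\Z[\sqrt2]$. Indeed, the equation $x_1^2+\ldots+x_{n-1}^2+\sqrt2\,x_n^2=1$ has infinitely many solutions in that ring by Dirichlet's unit theorem, but only constant polynomial solutions. We obtain no explicit value for $n_0(d,R)$, as we rely on a theorem of Dol'nikov and Karasev \cite{DK} whose proof gives no bound.

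The proof begins with a system $\B g$ all of whose lower-order perturbations can be solved by a polynomial formula. This reduces the problem to finding, for each integer point $\B x$, a polynomial map $\psi$ with $\psi(\bm 0)=\B x$ and $\B f(\psi)=\B f(\B x)+\B g$. The denominators of $\psi$ must be bounded independently of $\B x$, and its leading part must come from a fixed finite set. We fix $\B x$ and regard these conditions as a system of equations of differing degrees, to be solved by the theorem of Browning and Heath-Brown. Brandes \cite{brandes} treats the lines through a fixed point of a hypersurface in this way, excluding the points at which the Hessian has small rank. We cannot afford such an exclusion, and we avoid it by giving the unknowns suitable weights. What remains is a solubility condition over $\R$, which we verify in Section~\ref{S5}.

\medskip
\textbf{Notation.} The index $l$ always runs from $1$ to $R$, and $|\B x|$ is the Euclidean norm. Implicit constants depend on $d$ and $R$ only, and $n$ is taken to be large in terms of these. The system $\B F$ is non-singular throughout. For a system $\B E$ of $T$ polynomials, $\Sigma(\B E)$ denotes the set of all complex points at which its Jacobian matrix has rank less than $T$. A zero of $\B E$ over any field is \emph{non-singular} if that matrix has rank $T$ there. The empty set has infinite codimension. We write $\cal H_j$ for the space of forms of degree $j$ in $\B t=(t_1,\ldots,t_k)$, and $[P]_j$ for the component in $\cal H_j$ of a polynomial $P(\B t)$.

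\section{A universal system}\label{S2}

Our first lemma is proved by an induction on the degree. It is a polynomial counterpart of the inductions that occur in unirationality constructions (compare \cite{hmp,ramero}).

\begin{lem}\label{L2.1}
	Let $D_1,\ldots,D_R\in\N$. There exist $k\in\N$ and polynomials $g_l\in\Z[t_1,\ldots,t_k]$ with $\deg g_l\le D_l$ and $g_l(\bm 0)=0$ that have the following property. If $h_l(\B t)$ denotes the generic polynomial of degree $D_l-1$, then there is a $k$-tuple $\tau(\B h)$ of integral polynomials in the coefficients of $\B h$ such that $\tau(\bm 0)=\bm 0$ and
	\begin{align*}
		(g_l+h_l)(\tau(\B h))=0\qquad(1\le l\le R).
	\end{align*}
\end{lem}

\begin{proof}
	We use induction on $\max D_l$, for all $R$ simultaneously. If every $D_l$ equals $1$, take $g_l=t_l$ and $\tau(\B h)=-\B h$.

	Otherwise, consider the pairs $(l,\beta)$ with $\beta\in\Z_{\ge0}^R$ and $1\le\|\beta\|<D_l$, where $\|\beta\|$ is the sum of the entries of $\beta$. Apply the inductive hypothesis to the degrees $D_l-\|\beta\|$ indexed by these pairs. This gives polynomials $\gamma_{l,\beta}(\B v)$ and a map $\tau'$. With new variables $\B u=(u_1,\ldots,u_R)$, put $\B t=(\B u,\B v)$ and
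	\begin{align*}
		g_l(\B u,\B v)=u_l+\sum_{1\le\|\beta\|<D_l}\B u^\beta\gamma_{l,\beta}(\B v).
	\end{align*}
	Write $h_l=h_{l,0}(\B v)+\sum_\beta\B u^\beta h_{l,\beta}(\B v)$, with the same range of summation. Then $\deg h_{l,\beta}<D_l-\|\beta\|$. On taking $\B v=\tau'((h_{l,\beta}))$ we therefore have $\gamma_{l,\beta}(\B v)+h_{l,\beta}(\B v)=0$ for all pairs, and $g_l+h_l$ collapses to $u_l+h_{l,0}(\B v)$. We complete the definition of $\tau$ by setting $u_l=-h_{l,0}(\B v)$. When $\B h=\bm 0$, both $\B v$ and $\B u$ vanish.
\end{proof}

Set
\begin{align}\label{2.1}
	a=4d\qquad\text{and}\qquad e=2a,
\end{align}
and fix $k$, $\B g$ and $\tau$ as in Lemma~\ref{L2.1} with $D_l=ed_l$. Thus $k=O(1)$. Suppose that $\theta\in\cal H_e^n$ has rational coefficients and satisfies
\begin{align}\label{2.2}
	F_l(\theta)=[g_l]_{ed_l}\qquad(1\le l\le R).
\end{align}
Let $\psi=\psi_0+\ldots+\psi_{e-1}+\theta$, where $\psi_i\in\cal H_i^n$. For every $\B m$, the polynomial $h_l=f_l(\psi)-m_l-g_l$ has degree less than $ed_l$. We may therefore define
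\begin{align*}
	\Phi_\theta(\B m;\psi_0,\ldots,\psi_{e-1})=\psi(\tau(\B h)).
\end{align*}
This is a polynomial map over $\Q$ of degree $O(1)$ in $\B m$ and the $O(n)$ coefficients of the $\psi_i$.

Given a point $\B x$, denote by $\B E(\B f,\B x,\theta)$ the system consisting of all coefficients of the forms
\begin{align*}
	E_{l,j}=[f_l(\B x+\psi_1+\ldots+\psi_{e-1}+\theta)-g_l]_j\qquad(1\le l\le R,\ 1\le j<ed_l).
\end{align*}
These are $O(1)$ polynomials in the coefficients of $\psi_1,\ldots,\psi_{e-1}$.

\begin{lem}\label{L2.2}
	Assume \eqref{2.2}. Then $\B f(\Phi_\theta(\B m;\psi_0,\ldots,\psi_{e-1}))=\B m$ identically. Moreover, if $(\psi_1,\ldots,\psi_{e-1})$ is a zero of $\B E(\B f,\B x,\theta)$, then
	\begin{align*}
		\Phi_\theta(\B f(\B x);\B x,\psi_1,\ldots,\psi_{e-1})=\B x.
	\end{align*}
\end{lem}

\begin{proof}
	The polynomial $f_l(\psi)-m_l=g_l+h_l$ vanishes at $\tau(\B h)$, which is the first claim. In the situation of the second, the constant term of $h_l$ vanishes because $m_l=f_l(\B x)$, and its other components are the $E_{l,j}$. Hence $\B h=\bm 0$, and $\psi(\tau(\bm 0))=\psi(\bm 0)=\B x$.
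\end{proof}

\section{Weights and a non-singularity condition}\label{S3}

With respect to the ordinary degree, the leading forms of $\B E(\B f,\B x,\theta)$ involve the Taylor coefficients of $\B f$ at $\B x$, and these may be very degenerate. We therefore give each coefficient of $\psi_i$ the weight $\min\{i,e-i\}$.

Write $\psi_0=\B x$ and $\psi_e=\theta$ for the moment; both have weight zero. A term of $E_{l,j}$ that does not come from $g_l$ is a product of $r\le d_l$ factors taken from $\psi_{i_1},\ldots,\psi_{i_r}$, where $i_1+\ldots+i_r=j$. Its weight is at most $j$, with equality exactly when all $i_\nu\le a$. Its weight is also at most $re-j\le ed_l-j$, with equality exactly when $r=d_l$ and all $i_\nu\ge a$. Thus $E_{l,j}$ has weight at most $\min\{j,ed_l-j\}$, and its part of that weight is
\begin{align}\label{3.1}
	E^*_{l,j}=\begin{cases}
		[f_l(\B x+\psi_1+\ldots+\psi_a)]_j&\text{if }1\le j\le ad_l,\\
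		[F_l(\psi_a+\ldots+\psi_{e-1}+\theta)]_j&\text{if }ad_l<j<ed_l.
	\end{cases}
\end{align}
Let $\B E^*(\B f,\B x,\theta)$ be the system of coefficients of these forms. It is defined for every $\theta\in\cal H_e^n$, whether or not \eqref{2.2} holds, and we allow $\B f$, $\B x$ and $\theta$ to be complex. In the rest of this section we use only that $k,a=O(1)$, that $a\ge d$ and that $e=2a$. The results will also be needed with $k=1$ and $a=d$.

We collect three standard facts about dimension.

\begin{lem}\label{L3.1}
	The following statements hold over $\C$.
	\begin{enumerate}[(A)]
		\item Let the variables carry positive integer weights. Suppose that $P_i$ has weight at most $\delta_i$, and let $P_i^*$ be its part of weight $\delta_i$. Then the common zero set of the $P_i$ has codimension at least that of the $P_i^*$.
		\item If $Z$ is a non-empty closed cone and $L$ is a linear subspace, then $\codim Z$ is at least the codimension of $Z\cap L$ in $L$.
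		\item If all fibres over $\C^s$ of a constructible subset of $\C^s\times\C^N$ have codimension at least $r$, then its projection to $\C^N$ has codimension at least $r-s$.
	\end{enumerate}
\end{lem}

\begin{proof}
	The $P_i^*$ lie in the initial ideal of the ideal generated by the $P_i$, and passing to the initial ideal preserves dimension. This gives (A). Statement (B) is the affine dimension theorem, since every component of $Z$ contains the origin. Statement (C) follows by counting dimensions.
\end{proof}

Write $\rho(P)$ for the codimension of the set on which $\nabla P$ vanishes. By (A), we have $\rho(P)\ge\rho(P^*)$ when $P^*$ is the part of highest weight, or of highest degree, of $P$. By (B), we have $\rho(P)\ge\rho(P|_L)$ when $P$ is a form of degree at least two and $L$ is a linear subspace. Moreover, every non-trivial linear combination $F$ of forms $F_l$ of equal degree satisfies
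\begin{align}\label{3.2}
	\rho(F)\ge n-R.
\end{align}
Indeed, the $R$ forms $F_l$ have no non-trivial common zero on the cone $\nabla F=\bm 0$, so this cone has dimension at most $R$.

We call $\theta\in\cal H_e^n$ \emph{free} if the linear map
\begin{align*}
	\C^n\to\bigoplus_l\cal H_{e(d_l-1)},\qquad\B w\mapsto(\nabla F_l(\theta)\cdot\B w)_l
\end{align*}
is surjective. This is an open condition, and it is unaffected by scaling $\theta$. Multiplying by monomials, we see that for free $\theta$ and all $i\ge0$ the map
\begin{align}\label{3.3}
	\cal H_i^n\to\bigoplus_l\cal H_{e(d_l-1)+i},\qquad\chi\mapsto(\nabla F_l(\theta)\cdot\chi)_l
\end{align}
is surjective as well. In the next two proofs we use the fact that $\cal H_j$ is spanned by the $j$-th powers of linear forms.

\begin{lem}\label{L3.2}
	The set of $\theta\in\cal H_e^n$ that are not free has codimension at least $n-O(1)$.
\end{lem}

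\begin{proof}
	If $\theta$ is not free, there are linear functionals $\lambda_l$ on $\cal H_{e(d_l-1)}$, not all zero, with $\sum_l\lambda_l(\nabla F_l(\theta))=\bm 0$. Fix the $\lambda_l$, and let $\delta$ be the largest degree $d_l$ for which $\lambda_l\ne0$. Choose a linear form $\ell(\B t)$ such that $\lambda_l(\ell^{e(\delta-1)})\ne0$ for some $l$ with $d_l=\delta$. Take the parts of degree $\delta-1$ of our $n$ equations in $\theta$, and restrict them to the subspace $\theta=\ell^e\B z$. This produces the gradient of
	\begin{align*}
		\sum_{d_l=\delta}\lambda_l(\ell^{e(\delta-1)})F_l(\B z).
	\end{align*}
	By \eqref{3.2} and parts (A) and (B) of Lemma~\ref{L3.1}, the equations define a set of codimension at least $n-R$. The $\lambda_l$ range over a space of dimension $O(1)$, so part (C) completes the proof.
\end{proof}

The next lemma requires nothing of $\B x$ beyond a condition on the first derivatives of $\B f$.

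\begin{lem}\label{L3.3}
	Suppose that $\theta$ is free and that the Jacobian matrix of $\B f$ has rank $R$ at $\B x$. Then
	\begin{align*}
		\codim\Sigma(\B E^*(\B f,\B x,\theta))\ge n-O(1).
	\end{align*}
\end{lem}

\begin{proof}
	By Lemma~\ref{L3.1}(C), it suffices to show that $\rho(P)\ge n-R$ for every non-trivial linear combination $P$ of the members of the system. After passing to the part of highest weight, we may suppose that
	\begin{align*}
		P=\sum_{l:\,i\le ad_l}\lambda_l(E^*_{l,i})+\sum_{l:\,i<ad_l}\lambda'_l(E^*_{l,ed_l-i})
	\end{align*}
	for some $i\ge1$, where the functionals $\lambda_l,\lambda_l'$ are not all zero.

	Suppose first that $i<a$. The coefficients of $\psi_i$ and $\psi_{e-i}$ have weight $i$, so they enter $P$ only through the linear terms
	\begin{align*}
		\sum_l\lambda_l(\nabla f_l(\B x)\cdot\psi_i)+\sum_l\lambda'_l(\nabla F_l(\theta)\cdot\psi_{e-i}).
	\end{align*}
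	By the hypothesis on $\B x$ and the surjectivity of \eqref{3.3}, this linear form is not zero. Hence $\nabla P$ vanishes nowhere.

	Now let $i\ge a$, and let $\delta$ be the largest degree $d_l$ for which $\lambda_l$ or $\lambda'_l$ is non-zero. Then $\delta\le i\le a\delta$. The ordinary degree of $P$ is at most $\delta$, and its part of degree $\delta$ is
	\begin{align*}
		P^\circ=\sum_{d_l=\delta}\lambda_l\big([F_l(\psi_1+\ldots+\psi_a)]_i\big)+\sum_{d_l=\delta}\lambda'_l\big([F_l(\psi_a+\ldots+\psi_{e-1})]_{e\delta-i}\big),
	\end{align*}
	where the second sum is absent when $i=a\delta$.

	If some $\lambda_l$ with $d_l=\delta$ is non-zero, choose a linear form $\ell$ with $\lambda_l(\ell^i)\ne0$. Restrict to the subspace on which $\psi_j=\ell^j\B z$ for $j\le a$ and $\psi_j=0$ for $j>a$. If the second sum is present then $e\delta-i>a\delta$, so it vanishes there. The first sum becomes
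	\begin{align*}
		c\sum_{d_l=\delta}\lambda_l(\ell^i)F_l(\B z),
	\end{align*}
	where $c>0$ is the coefficient of $s^i$ in $(s+\ldots+s^a)^\delta$. Thus $\rho(P)\ge\rho(P^\circ)\ge n-R$ by \eqref{3.2}.

	If all these $\lambda_l$ vanish, choose $\ell$ with $\lambda'_l(\ell^{e\delta-i})\ne0$ for some $l$ with $d_l=\delta$, and put $\psi_j=\ell^j\B z$ for all $j$. Since $a\delta\le e\delta-i\le(e-1)\delta$, the coefficient of $s^{e\delta-i}$ in $(s^a+\ldots+s^{e-1})^\delta$ is positive, and we conclude in the same way.
\end{proof}

\section{Solutions with bounded denominators}\label{S4}

We use the circle method in the following form. It is contained in Theorem~1.2, Corollary~1.3 and Theorem~1.6 of \cite{bhb}, together with the remarks following Theorems~1.2 and~1.7 there. For inhomogeneous polynomials see also \cite[Theorem~1.1]{FM}.

\begin{lem}[Browning and Heath-Brown]\label{L4.1}
	Let $\B E$ be a system of $T$ integral polynomials of degrees between $1$ and $D$ in $N$ variables, with leading forms $\B E^*$. Suppose that $N$ and $\codim\Sigma(\B E^*)$ both exceed $T^2D^22^{D-1}$. Assume that $\B E$ has a non-singular zero in $\Z_p^N$ for every prime $p$, and that $\B E^*$ has a non-singular real zero $\B y^*$. Then every open cone containing $\B y^*$ contains an integer zero of $\B E$.
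\end{lem}

We need a weighted version for families. Let $y_1,\ldots,y_N$ have weights $w_1,\ldots,w_N\in\N$, and fix integers $D_1,\ldots,D_T$ between $1$ and $D$. Let $\B E_{\B x}$ be a system of $T$ polynomials in $\B y$ with coefficients in $\Q[\B x]$, the $i$-th of which has weight at most $D_i$. Write $\B E^*_{\B x}$ for the system of their parts of weight $D_i$. Finally, let $P_1,\ldots,P_s\in\Z[\B x]$ and $q\in\N$.

\begin{prop}\label{P4.2}
	There is a number $r=r(T,D)$ with the following property. Suppose that $N\ge r$, and that $\codim\Sigma(\B E^*_{\B x})\ge r$ for every complex $\B x$ at which the $P_i$ do not all vanish. Then there exists $M\in\N$ such that $\B E_{\B x}$ has a zero in $M^{-1}\Z^N$ for every integer vector $\B x$ for which
	\begin{enumerate}[(i)]
		\item $\gcd(P_1(\B x),\ldots,P_s(\B x))$ divides $q$, and
		\item $\B E^*_{\B x}$ has a non-singular real zero $\B y^*$.
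	\end{enumerate}
	If all the $w_i$ equal $1$, the zero may be taken in any open cone containing $\B y^*$.
\end{prop}

\begin{proof}
	Wooley \cite{wooley} showed that $T$ forms of degree $\delta$ over $\Q_p$ in more than $(T\delta^2)^{2^{\delta-1}}$ variables have a non-trivial common zero. Take $r$ larger than this number for $\delta=D!$, and larger than both $2T$ and $T^2D^22^{D-1}$. By raising forms to suitable powers, we see that any $T$ forms of degree at most $D$ in $r$ variables have a non-trivial zero over every $\Q_p$.

	Assume first that all the $w_i$ equal $1$. The hypothesis on $\Sigma(\B E^*_{\B x})$ is a first-order statement. It therefore persists over all algebraically closed fields of characteristic zero, and over those of characteristic $p\ge p_0$ for some $p_0$. We take $p_0$ larger than $q$ and all denominators that occur.

	Let $p\ge p_0$ and let $\B x$ satisfy (i), so that the $P_i(\B x)$ do not all vanish modulo $p$. The homogenised system defines a set $Y\subseteq\mathbb P^N$ over $\overline{\F}_p$. Let $Y_1$ be the subset on which the Jacobian matrix with respect to $\B y$ has rank less than $T$. The points at infinity of $Y_1$ come from $\Sigma(\B E^*_{\B x})$, so $\dim Y_1\le N-r$. Every component of $Y$ has dimension at least $N-T$. Two distinct components would meet inside $Y_1$ in dimension at least $N-2T$, which is impossible. Hence $Y$ is absolutely irreducible of dimension $N-T$. It does not lie in the hyperplane at infinity, because it is transversal to that hyperplane outside $Y_1$. After increasing $p_0$ in terms of $N$, $T$ and $D$, the Lang--Weil estimate \cite{LW} provides an affine $\F_p$-point of $Y\setminus Y_1$. By Hensel's lemma, $\B E_{\B x}$ has a non-singular zero in $\Z_p^N$.

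	Now let $p<p_0$, and consider the compact set $K_p$ of vectors $\B x$ over $\Z_p$ with $\max_i|P_i(\B x)|_p\ge|q|_p$. For $\B x\in K_p$, a general $r$-dimensional subspace of $\Q_p^N$ meets the cone $\Sigma(\B E^*_{\B x})$ at most in the origin. By our choice of $r$, this subspace contains a non-trivial zero of $\B E^*_{\B x}$, and that zero is non-singular. As $\eta\to0$ in $\Q_p$, the polynomials $\eta^{D_i}E_{\B x,i}(\B y/\eta)$ tend to $E^*_{\B x,i}(\B y)$. The implicit function theorem thus shows that $\B E_{\B x}$ has a non-singular zero in $p^{-\nu}\Z_p^N$ for some $\nu\ge0$. It also shows that the same $\nu$ serves for all points of $K_p$ near $\B x$. By compactness, one exponent $\nu_p$ serves for all of $K_p$.

	Put $M=\prod_{p<p_0}p^{\nu_p}$. For $\B x$ satisfying (i) and (ii), we clear the denominators in $\B E_{\B x}(\B y/M)$ and apply Lemma~\ref{L4.1}. This proves the proposition when all the $w_i$ equal $1$.

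	In the general case we substitute $\B y=\pi(\B z)$, where
	\begin{align*}
		y_i=\sum_{\nu=1}^r(-1)^\nu z_{i,\nu}^{w_i}\qquad(1\le i\le N).
	\end{align*}
	The $i$-th member of $\B E_{\B x}\circ\pi$ has degree at most $D_i$, and the parts of these degrees form the system $\B E^*_{\B x}\circ\pi$. All fibres of $\pi$ have the same dimension. Moreover, $\pi$ is a submersion wherever all the vectors $\B z_i=(z_{i,\nu})_\nu$ are non-zero, which is the case outside a set of codimension $r$. Hence $\codim\Sigma(\B E^*_{\B x}\circ\pi)\ge r$. Every real $\B y$ has a real preimage with all $\B z_i$ non-zero, so (ii) is inherited too. We may therefore apply the case already treated, and then replace $M$ by $M^{\max w_i}$.
\end{proof}

\section{Understanding the real place}\label{S5}

It remains to find non-singular real zeros of the system \eqref{3.1}. A form of even degree need not vanish on any real plane, so we work with spheres in place of linear spaces. Our tool is the polynomial analogue of Dvoretzky's theorem, which was conjectured by Gromov and Milman.

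\begin{lem}[Dol'nikov and Karasev]\label{L5.1}
	Given $K,s,d\in\N$, there exists $n_1$ with the following property. For any $s$ forms of degree at most $d$ on $\R^{n_1}$, there is a $K$-dimensional subspace on which each form of odd degree vanishes and each form of even degree $j$ is a constant multiple of $|\B v|^j$.
\end{lem}

For one form this is contained in \cite[Theorems~1 and~4]{DK}. The general case follows by applying that result repeatedly, since the conclusion passes to subspaces.

We also need a real curve of bounded degree through an arbitrary real zero of $\B F$. We obtain it by gluing a complex curve to its conjugate. This is an explicit version of a device of Koll\'ar \cite{kollar}.

\begin{lem}\label{L5.2}
	Let $\bxi$ be a non-trivial real zero of $\B F$. There is a subspace $B\subseteq\R^n$ of dimension $O(1)$ which contains $\bxi$ and has the following property. Suppose that $H_1,\ldots,H_R$ are real polynomials on $B\times\R$ satisfying
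	\begin{align}\label{5.1}
		H_l(\lambda\B b,\lambda^2c)=\lambda^{d_l}H_l(\B b,c)\qquad\text{and}\qquad H_l(\B b,0)=F_l(\B b).
	\end{align}
	Then there are polynomials $\B b(\sigma)$ and $c(\sigma)$ with $\B H(\B b(\sigma),c(\sigma))=\bm 0$, of the shape
	\begin{align*}
		\B b(\sigma)=\bxi+\B b_1\sigma+\ldots+\B b_{2d}\sigma^{2d},\qquad c(\sigma)=c_1\sigma+\ldots+c_{4d}\sigma^{4d},
	\end{align*}
	where all $\B b_j$ lie in $B$ and all $c_j$ are positive.
\end{lem}

\begin{proof}
	Let $n_2=O(1)$ be large. By Bertini's theorem, a general subspace $B'\subseteq\R^n$ of dimension $n_2$ has the property that $\B F|_{B'}$ is non-singular. We may also suppose that the differential of $\B F$ at $\bxi$ maps $B'$ onto $\R^R$. Put $B=B'+\R\bxi$.

	Consider polynomials $Z(t)=\B z_1t+\ldots+\B z_dt^d$ with coefficients in $B'\otimes\C$, and the system
	\begin{align}\label{5.2}
		[F_l(\bxi+Z(t))]_j=0\qquad(1\le l\le R,\ 1\le j\le dd_l).
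	\end{align}
	This is a subsystem of \eqref{3.1} with $k=1$ and $a=d$, formed for the polynomials $\B F(\bxi+\B z)$ on $B'$ at the point $\B z=\bm 0$. If $\B z_0$ is a non-trivial complex zero of $\B F|_{B'}$, then $\theta=t^{2d}\B z_0$ is free. Lemma~\ref{L3.3} therefore shows that the Jacobian matrix of \eqref{5.2} has full rank outside a set of codimension $n_2-O(1)$. On the other hand, the solutions of \eqref{5.2} include $Z=0$, so they have codimension at most $Rd^2$. When $n_2$ is large enough, there is consequently a non-singular solution $Z_0$.

	For real $\eps\ne0$, define the real rational functions
	\begin{align*}
		\tilde{\B b}(s)=\bxi+Z\Big(\frac{\eps}{s-\ii}\Big)+\overline Z\Big(\frac{\eps}{s+\ii}\Big),\qquad\tilde c(s)=\frac{\eps^2}{s-\ii}+\frac{\eps^2}{s+\ii},
	\end{align*}
	where $\ii=\sqrt{-1}$ and the coefficients of $\overline Z$ are conjugate to those of $Z$. Put $t=\eps/(s-\ii)$. Near $s=\ii$ we have
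	\begin{align*}
		\frac{\eps}{s+\ii}=\sum_{\nu\ge0}(-1)^\nu\Big(\frac{\eps}{2\ii}\Big)^{\nu+1}t^{-\nu}.
	\end{align*}
	Hence $H_l(\tilde{\B b},\tilde c)$ is a Laurent series in $t^{-1}$, and its principal part at $s=\ii$ is given by the coefficients of $t,\ldots,t^{dd_l}$. These coefficients are polynomials in $Z$, $\overline Z$ and $\eps$. At $\eps=0$ they reduce to the polynomials in \eqref{5.2}, which define a submersion at $Z_0$. By the real implicit function theorem, they all vanish for some small $\eps>0$ and some $Z$ near $Z_0$.

	With this choice, $H_l(\tilde{\B b},\tilde c)$ has no pole at $\ii$. Being real, it has none at $-\ii$ either. It is therefore equal to its value at $s=\infty$, which is $F_l(\bxi)=0$.

	Finally, substitute $s=1+1/\sigma$, so that $(s\mp\ii)^{-1}=\sigma/(1+(1\mp\ii)\sigma)$, and write $\kappa=1+2\sigma+2\sigma^2$. Then $\B b=\kappa^d\tilde{\B b}$ is a polynomial of degree at most $2d$ with constant term $\bxi$. Furthermore,
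	\begin{align*}
		c=\kappa^{2d}\tilde c=2\eps^2\sigma(1+\sigma)\kappa^{2d-1}
	\end{align*}
	has the required shape. By \eqref{5.1}, the pair $(\B b,c)$ is again a zero of $\B H$.
\end{proof}

We now return to the values of $k$, $a$ and $e$ fixed in Section~\ref{S2}.

\begin{prop}\label{P5.3}
	Let $\bxi$ be a non-trivial real zero of $\B F$. Then there is a real and free $\theta\in\cal H_e^n$ with $\B F(\theta)=\bm 0$, for which $\B E^*(\B F,\bxi,\theta)$ has a non-singular real zero.
\end{prop}

\begin{proof}
	Let $K=O(1)$ be the number of monomials $\B t^\beta$ with $1\le\|\beta\|\le e$. We identify $(\psi_1,\ldots,\psi_e)$ with the $K$-tuple of its coefficient vectors. Let $\cal Z\subseteq(\C^n)^K$ be the set of tuples for which $\psi_e$ is not free, or else $(\psi_1,\ldots,\psi_{e-1})\in\Sigma(\B E^*(\B F,\bxi,\psi_e))$. Lemmata~\ref{L3.2} and~\ref{L3.3} give $\codim\cal Z\ge n-O(1)$. In view of \eqref{3.1}, it suffices to find a real tuple outside $\cal Z$ which satisfies
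	\begin{align}\label{5.3}
		\B F(\bxi+\psi_1+\ldots+\psi_a)=\bm 0\qquad\text{and}\qquad\B F(\psi_a+\ldots+\psi_e)=\bm 0,
	\end{align}
	since we may then take $\theta=\psi_e$.

	Let $B$ be as in Lemma~\ref{L5.2}. For a linear map $A\colon\R^{n_1}\to\R^n$, expand the polynomials $F_l(\B b+A\B v)$ into monomials in the coordinates of $\B b\in B$. The coefficients are forms in $\B v$ of degree at most $d$, and their number is $O(1)$ independently of $n_1$. Fix $n_1=O(1)$ so large that Lemma~\ref{L5.1} applies to this many forms, with our value of $K$.

	We claim that $A$ can be chosen in such a way that
	\begin{align}\label{5.4}
		(\B b_\beta+A\B w_\beta)_\beta\notin\cal Z
	\end{align}
	for all $\B b_\beta\in B$ and all linearly independent $\B w_\beta\in\R^{n_1}$. To see this, allow all of these objects to be complex. For fixed $\B b_\beta$ and $\B w_\beta$, the tuple in \eqref{5.4} is a surjective affine function of $A$. Thus \eqref{5.4} fails only for $A$ in a set of codimension $n-O(1)$. The $\B b_\beta$ and $\B w_\beta$ depend on $O(1)$ parameters, so by Lemma~\ref{L3.1}(C) all exceptional $A$ lie in a proper subvariety. Any real $A$ outside this subvariety will do.

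	By Lemma~\ref{L5.1}, there is a $K$-dimensional subspace $U\subseteq\R^{n_1}$ such that
	\begin{align}\label{5.5}
		F_l(\B b+A\B v)=H_l(\B b,|\B v|^2)\qquad(\B b\in B,\ \B v\in U),
	\end{align}
	where the polynomials $H_l$ satisfy \eqref{5.1}. Let $(\B v_\beta)$ be an orthonormal basis of $U$, and take $\B b(\sigma)$ and $c(\sigma)$ from Lemma~\ref{L5.2}. Recall from \eqref{2.1} that $a=4d$. The coefficient of $\sigma^{ad_l/2}$ in $H_l(\B b(\sigma),c(\sigma))$ vanishes, which means that
	\begin{align}\label{5.6}
		H_l(\B b_{a/2},c_a)=0.
	\end{align}

	Write $Q=t_1^2+\ldots+t_k^2$, and define positive numbers $\gamma_\beta$ by
	\begin{align*}
		c(Q)=\sum_{1\le\|\beta\|\le a}\gamma_\beta^2\B t^{2\beta},\qquad c_a(Q+Q^2)^a=\sum_{a\le\|\beta\|\le e}\gamma_\beta^2\B t^{2\beta}.
	\end{align*}
	This is possible because the $c_j$ are positive. The two definitions agree for $\|\beta\|=a$, where both refer to $c_aQ^a$. Now put
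	\begin{align*}
		\psi^-&=\B b(Q)+A\sum_{1\le\|\beta\|\le a}\gamma_\beta\B t^\beta\B v_\beta,\\
		\psi^+&=(Q+Q^2)^{a/2}\B b_{a/2}+A\sum_{a\le\|\beta\|\le e}\gamma_\beta\B t^\beta\B v_\beta.
	\end{align*}
	The terms of $\psi^-$ have degrees between $0$ and $a$, those of $\psi^+$ have degrees between $a$ and $e$, and the two parts of degree $a$ coincide. We may thus write $\psi^-=\bxi+\psi_1+\ldots+\psi_a$ and $\psi^+=\psi_a+\ldots+\psi_e$. From \eqref{5.5}, \eqref{5.1} and \eqref{5.6} we obtain
	\begin{align*}
		F_l(\psi^-)=H_l(\B b(Q),c(Q))=0,\qquad F_l(\psi^+)=(Q+Q^2)^{ad_l/2}H_l(\B b_{a/2},c_a)=0,
	\end{align*}
	which is \eqref{5.3}. The vectors $\gamma_\beta\B v_\beta$ are linearly independent, so \eqref{5.4} shows that our tuple lies outside $\cal Z$.
\end{proof}

\section{Endgame}\label{S6}

We first show that finitely many rational choices of $\theta$ are enough for all large $\B x$.

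\begin{lem}\label{L6.1}
	There exist $C\in\N$ and a finite set $\Theta$ of free rational solutions of \eqref{2.2} with the following property. For every $\B x\in\R^n$ satisfying \eqref{1.1}, there is some $\theta\in\Theta$ for which $\B E^*(\B f,\B x,\theta)$ has a non-singular real zero.
\end{lem}

\begin{proof}
	Let $\Xi$ be the compact set of real zeros of $\B F$ on the unit sphere. For $\bxi\in\Xi$, take $\theta_{\bxi}$ from Proposition~\ref{P5.3}. Consider real triples $(\B f',\bxi',\theta')$ in which $\B f'$ has leading forms $\B F$. By the implicit function theorem there is $\eps_{\bxi}>0$ such that, whenever $\B f'$, $\bxi'$ and $\theta'$ lie within $\eps_{\bxi}$ of $\B F$, $\bxi$ and $\theta_{\bxi}$ respectively, $\theta'$ is free and $\B E^*(\B f',\bxi',\theta')$ has a non-singular real zero.

	View \eqref{2.2} as a system of $O(1)$ equations in the coefficients of $\theta$, all of weight $1$. Its leading forms are the coefficients of the $F_l(\theta)$, and their differential is the map \eqref{3.3} with $i=e$. They therefore have full Jacobian rank at every free $\theta$. In particular, $\theta_{\bxi}$ is a non-singular real zero of these forms. By Lemma~\ref{L3.2}, we may apply Proposition~\ref{P4.2} to this single system. We obtain a rational solution $\theta=Y\theta'$ of \eqref{2.2}, where $Y>0$ and $\theta'$ lies within $\eps_{\bxi}$ of $\theta_{\bxi}$.

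	Choose finitely many points $\bxi\in\Xi$ such that the open balls of radius $\eps_{\bxi}$ around them cover $\Xi$, and let $\Theta$ consist of the corresponding solutions $\theta$. Given $\B x$ satisfying \eqref{1.1}, put
	\begin{align*}
		X=|\B x|,\qquad\bxi'=\B x/X,\qquad f_l'(\B z)=X^{-d_l}f_l(X\B z).
	\end{align*}
	As $C\to\infty$, we have $\B f'\to\B F$ and $\B F(\bxi')\to\bm 0$, uniformly in $\B x$. For large $C$, one of the chosen points $\bxi$ therefore has $\bxi'$ within $\eps_{\bxi}$ of $\bxi$ and $\B f'$ within $\eps_{\bxi}$ of $\B F$. (If $\Xi$ is empty, then no $\B x$ satisfies \eqref{1.1} for large $C$.) Let $\theta=Y\theta'$ be the corresponding member of $\Theta$, and let $(\psi'_1,\ldots,\psi'_{e-1})$ be a non-singular real zero of $\B E^*(\B f',\bxi',\theta')$. Set
	\begin{align*}
		\psi_i=X^{1-i/a}\psi_i'\quad(1\le i\le a),\qquad\psi_i=Y^{i/a-1}\psi_i'\quad(a\le i<e),
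	\end{align*}
	noting that both formul{\ae} give $\psi_a=\psi_a'$. Under this substitution, the form $E^*_{l,j}$ attached to $(\B f,\B x,\theta)$ becomes the one attached to $(\B f',\bxi',\theta')$, multiplied by $X^{d_l-j/a}$ if $j\le ad_l$ and by $Y^{j/a-d_l}$ otherwise. Thus $(\psi_1,\ldots,\psi_{e-1})$ is a non-singular real zero of $\B E^*(\B f,\B x,\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
	Take $C$ and $\Theta$ from Lemma~\ref{L6.1}. For each $\theta\in\Theta$ we apply Proposition~\ref{P4.2} to the family $\B E_{\B x}=\B E(\B f,\B x,\theta)$. We use the weights of Section~\ref{S3}, and for the $P_i$ we take the $R\times R$ minors of the Jacobian matrix of $\B f$. Here $T$ and $D$ are $O(1)$, so Lemma~\ref{L3.3} confirms the hypothesis of the proposition when $n$ is large in terms of $d$ and $R$. Let $M$ be a common multiple of the resulting denominators.

	Suppose that $\B x\in\Z^n$ satisfies \eqref{1.1} and $\Delta(\B x)\mid q$. Then for some $\theta\in\Theta$ the system $\B E(\B f,\B x,\theta)$ has a zero with all coordinates in $M^{-1}\Z$. By Lemma~\ref{L2.2}, the maps $(\B m,\B u)\mapsto\Phi_\theta(\B m;\B u/M)$ with $\theta\in\Theta$ have the required properties. They have degree $O(1)$, and $\B u$ has $O(n)$ coordinates.
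\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
	Since $\cal V$ is smooth, the Nullstellensatz shows that the ideal of $\Z[\B x]$ generated by the $f_l$ and the Jacobian minors contains some $q\in\N$. Hence $\Delta(\B x)\mid q$ for all $\B x\in\cal V(\Z)$. Only finitely many points of $\cal V(\Z)$ fail to satisfy \eqref{1.1}, and each of them is a polynomial family by itself. By Theorem~\ref{T1.3}, every other point is a value at an integer vector of one of the maps $\phi(\B u)=\Phi_j(\bm 0,\B u)$. All values of these maps lie on $\cal V$.

	Let $L$ be a common denominator of the coefficients of $\phi$. For an integer vector $\B u_0$, the polynomial $\phi(\B u_0+L\B u)-\phi(\B u_0)$ has integer coefficients. The integer points among the values of $\phi$ are therefore precisely the members of the families $\phi(\B u_0+L\B u)$, where $\B u_0$ runs over those residues modulo $L$ for which $\phi(\B u_0)$ is integral. This expresses $\cal V(\Z)$ as a finite union of polynomial families, with the stated bounds on the degree and the number of parameters.

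	It remains to see that all the data can be computed. Lemma~\ref{L2.1} is constructive, and $q$ can be found by a search. The first-order theories of $\R$ and of each $\Q_p$ are decidable (see \cite{cohen}). We may thus enumerate the pairs $(C,\Theta)$ until we meet one with the property in Lemma~\ref{L6.1}. The number $p_0$ in the proof of Proposition~\ref{P4.2} is computable by quantifier elimination for algebraically closed fields, together with an explicit Lang--Weil estimate \cite{CM}. For $p<p_0$, the assertion that a given exponent serves for all of $K_p$ is a first-order statement about $\Q_p$, so $\nu_p$ is found by trying $0,1,2,\ldots$ in turn. This determines $M$, and with it the families.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
	When $m\ne0$, the variety $F(\B x)=m$ is smooth by Euler's identity, and Theorem~\ref{T1.1} applies. Suppose that $m=0$. By the Nullstellensatz there are $q,\nu\in\N$ such that each $qx_i^\nu$ lies in the ideal of $\Z[\B x]$ generated by the partial derivatives of $F$. Thus $\Delta(\B x)\mid q$ for all primitive $\B x$. The preceding argument then covers the primitive zeros of $F$ by finitely many polynomial families of zeros. We multiply each of these by one further parameter and adjoin the origin.
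\end{proof}

\begin{thebibliography}{99}

\bibitem{birch} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.

\bibitem{brandes} J.~Brandes, \emph{The density of rational lines on hypersurfaces: a bihomogeneous perspective}, Monatsh. Math. \textbf{195} (2021), 191--231.

\bibitem{bhb} T.~D. Browning and D.~R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. \textbf{19} (2017), 357--394.

\bibitem{CM} A.~Cafure and G.~Matera, \emph{Improved explicit estimates on the number of solutions of equations over a finite field}, Finite Fields Appl. \textbf{12} (2006), 155--185.

\bibitem{CZ} Q.~Chen and Y.~Zhu, \emph{Strong approximation over function fields}, arXiv:1510.04647.

\bibitem{cohen} P.~J. Cohen, \emph{Decision procedures for real and $p$-adic fields}, Comm. Pure Appl. Math. \textbf{22} (1969), 131--151.

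\bibitem{DK} V.~L. Dol'nikov and R.~N. Karasev, \emph{Dvoretzky type theorems for multivariate polynomials and sections of convex bodies}, Geom. Funct. Anal. \textbf{21} (2011), 301--318; arXiv:1009.0392.

\bibitem{FM} C.~Frei and M.~Madritsch, \emph{Forms of differing degrees over number fields}, Mathematika \textbf{63} (2017), 92--123.

\bibitem{grechuk1} B.~Grechuk, \emph{On the smallest open Diophantine equations}, arXiv:2204.11624.

\bibitem{grechuk2} B.~Grechuk, \emph{A systematic approach to Diophantine equations: open problems}, arXiv:2404.08518.

\bibitem{hmp} J.~Harris, B.~Mazur and R.~Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem{kollar} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. (2) \textbf{150} (1999), 357--367.

\bibitem{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

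\bibitem{LN} M.~Larsen and D.~Q.~N. Nguyen, \emph{Polynomial parametrization for $\mathrm{SL}_2$ over quadratic number rings}, arXiv:1808.05349.

\bibitem{nguyen} D.~Q.~N. Nguyen, \emph{Polynomial parametrization of $\mathrm{SL}_2$ over global function field rings}, arXiv:2610.12705.

\bibitem{ramero} L.~Ramero, \emph{Effective estimates for unirationality}, Manuscripta Math. \textbf{68} (1990), 435--445.

\bibitem{skolem} Th.~Skolem, \emph{Diophantische Gleichungen}, Springer, Berlin, 1938.

\bibitem{vas} L.~Vaserstein, \emph{Polynomial parametrization for the solutions of Diophantine equations and arithmetic groups}, Ann. of Math. (2) \textbf{171} (2010), 979--1009.

\bibitem{wooley} T.~D. Wooley, \emph{On the local solubility of Diophantine systems}, Compositio Math. \textbf{111} (1998), 149--165.

\end{thebibliography}

\end{document}
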